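\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\aclM}{\operatorname{acl}_{\mathcal M}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathbb F}
\newcommand{\m}{\mathfrak m}

\begin{document}

\title{Reconstructing Curves over Finite Fields via Model Theory}
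\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Zilber, a curve $C$ of genus $g\geq 2$ over an algebraically closed field $K$ can be recovered from the abstract group $J(K)$ of points of its Jacobian together with the subset $C(K)$. We prove that the finite pair $(J(\F_q),C(\F_q))$ already suffices when $q$ is large in terms of $g$: every isomorphism between two such pairs comes from an isomorphism of schemes. This holds in every characteristic, and also for generalized Jacobians.

The main step is a Restricted Trichotomy theorem for pseudofinite fields. A non-linear structure on a one-dimensional definable set in such a field interprets the field, under a separability condition which is automatic in characteristic zero and always holds for Jacobians.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{History and Motivation}
Bogomolov, Korotiaev and Tschinkel \cite{BKT} proposed a Torelli theorem for curves over finite fields in which the Jacobian is regarded only as an abstract group. We begin with the language needed to discuss it.

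\begin{definition}
A \textit{curve with modulus} over a perfect field $K$ is a smooth, projective, geometrically irreducible curve $\overline C$ with an effective divisor $\m$ of degree different from $1$. We write $J$ for its generalized Jacobian and $C=\overline C\setminus\operatorname{supp}(\m)$. We fix a divisor $D$ of degree one on $C$, and map $C$ to $J$ by $x\mapsto[x-D]$. When $J\neq0$ we identify $C$ with its image.

Let $(\overline C{}',\m')$ be a second curve with modulus, over a field $L$. An \textit{abstract isomorphism} between the two is a group isomorphism $\phi:J(K)\to J'(L)$ with $\phi(C(K))=C'(L)$. We call $\phi$ \textit{geometric} if it is induced by a field isomorphism $\sigma:K\to L$ followed by an $L$-isomorphism $(\overline C,\m)^\sigma\to(\overline C{}',\m')$.
\end{definition}

The main case is $\m=0$, where $J$ is the usual Jacobian and $\dim(J)$ is the genus. The conjecture of \cite{BKT} was settled by the following theorem.

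\begin{fact}[Zilber \cite{Zil}]\label{F: zilber}
Over algebraically closed fields, an abstract isomorphism between projective curves of genus at least $2$ is a field isomorphism followed by a bijective isogeny.
\end{fact}

Castle and Hasson \cite{CH} extended this to subvarieties of semiabelian varieties, and Castle, Dan-Cohen and Hasson \cite{CDH} to generalized Jacobians. These results rest on the Restricted Trichotomy for algebraically closed fields. When applied to a curve over $\F_q$, they therefore take the infinite group $J(\overline{\F}_q)$ as input. This leaves the following question.

\begin{question}\label{Q: main}
Is a curve over $\F_q$ determined by the finite group $J(\F_q)$ and its subset $C(\F_q)$?
\end{question}

\subsection{Main Results}
There are two evident obstructions. If $\dim(J)=1$, then $C$ is all or almost all of $J$. If $q$ is small compared with the genus, then $C(\F_q)$ can be empty. Away from these, the answer is yes.

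\begin{introtheorem}\label{T: finite}
For every $g$ there is $q_0(g)$ with the following property. Take two curves with modulus, over finite fields $\F_q$ and $\F_{q'}$, whose generalized Jacobians have dimensions between $2$ and $g$. If $q\geq q_0(g)$, then every abstract isomorphism between them is geometric.
\end{introtheorem}

Thus a global function field of genus at least $2$, with enough constants, is determined by its class group and the classes of its primes of degree one. For a character $\chi$ of $J(\F_q)$, the linear coefficient of the $L$-function $L(\chi,T)$ is $\sum_{x\in C(\F_q)}\chi(x)$. So Fourier inversion gives:

\begin{corollary}\label{C: L}
Take two curves with modulus as in Theorem \ref{T: finite}, with $q\geq q_0(g)$. Suppose $\chi\mapsto\chi'$ is an isomorphism between the character groups of $J(\F_q)$ and $J'(\F_{q'})$ such that $L(\chi,T)\equiv L(\chi',T)\pmod{T^2}$ for all $\chi$. Then $(\overline C,\m)$ and $(\overline C{}',\m')$ are isomorphic as schemes with a divisor.
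\end{corollary}

We deduce Theorem \ref{T: finite} from a statement about infinite fields. Call a field \textit{admissible} if it is perfect, its absolute Galois group is procyclic, and every geometrically irreducible variety over it has a rational point. Examples are the pseudofinite fields (in particular, infinite ultraproducts of finite fields), the infinite algebraic extensions of finite fields, and the algebraically closed fields.

\begin{introtheorem}\label{T: admissible}
Over admissible fields, every abstract isomorphism between curves with modulus whose generalized Jacobians have dimension at least $2$ is geometric.
\end{introtheorem}

\subsection{A Trichotomy for Pseudofinite Fields}
Adapting the terminology of \cite{CH}, a \textit{$K$-relic} is a structure whose universe and basic relations are definable in the field $K$. A relic with one-dimensional universe $X$ is \textit{non-linear} if it defines a two-parameter family of curves in $X^2$. It is \textit{separably non-linear} if the slopes of the curves through a point vary separably with the parameter. See Definition \ref{D: nonlinear} for both notions. The model-theoretic result behind Theorem \ref{T: admissible} does not involve groups.

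\begin{introtheorem}\label{T: trichotomy}
Let $K$ be an admissible field, for example a pseudofinite field, and let $\M$ be a $K$-relic whose universe has dimension one. Assume that either
\begin{enumerate}
\item $K$ has characteristic zero and $\M$ is non-linear, or
\item $\M$ is separably non-linear.
\end{enumerate}
Then $\M$ interprets a field which is $K$-definably isomorphic to $K$.
\end{introtheorem}

We do not treat inseparable families or universes of higher dimension. In particular, the finite field analog of \cite{CH} for subvarieties of higher dimension is left open. We also do not compute $q_0(g)$.

\subsection{For those outside model theory}
Over an algebraically closed field, one recognizes a missing limit point $P$ of a plane curve $Y$ by counting: the curves through $P$ meet $Y$ in too few points. Over a finite field the number of rational intersection points fluctuates, and a single count says nothing. We use the \emph{largest} count among the curves through $P$. An average over a Frobenius coset shows that this maximum goes up when the curves are allowed to move away from $P$ (Lemma \ref{L: counting}). An equidistribution statement shows that for a typical point it does not (Section \ref{S: incidences}). So limit points are visible in the combinatorial data, up to finite ambiguity (Theorem \ref{T: limit}).

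Tangents are limits of secants, and slopes can be added and multiplied. From this we recover all algebraic dependence relations among points. Those relations determine the field.

\subsection{Relation to other work}
For algebraically closed fields, Theorem \ref{T: trichotomy} is part of the Restricted Trichotomy, due to Rabinovich \cite{Ra}, Hasson and Sustretov \cite{HS}, Castle \cite{Ca}, and Castle, Hasson and Ye \cite{CHY}. A recent application to Zariski topologies is \cite{CO}. Relics of pseudofinite fields are usually unstable, so these results do not apply to them, and we do not use them. As far as we know, Theorems \ref{T: finite}--\ref{T: trichotomy} are new for fields that are not algebraically closed.

Booher and Voloch \cite{BV1,BV2} recover curves from $L$-functions. Their result for unramified characters uses all constant field extensions, while Corollary \ref{C: L} uses none. Koll\'ar, Lieblich, Olsson and Sawin \cite{KLOS} show that reconstruction from linear equivalence fails for curves over general fields, and they ask for a better understanding of that case.

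Several of our ideas are borrowed. The calculus of slopes goes back to \cite{MP,Ra}. Detecting limit points by counting intersections is a central device of \cite{EHP,Ca}. Section \ref{S: incidences} is a sparse relative of Tao's algebraic regularity lemma \cite{Tao}. The passage from algebraic dependence to a field is the theorem of Evans and Hrushovski \cite{EH}, in the form given by Gismatullin \cite{Gi}.

\section{Admissible Fields}

Admissibility is preserved by elementary equivalence, so we may work in a large model.

\begin{assumption}\label{A: field}
\textbf{Fix an admissible field $K$, taken to be a monster model, and a small elementary subfield $K_0$.} We take $K$ big enough that its relics in small languages are also saturated and homogeneous over small sets. A \textit{model} is a small elementary subfield containing $K_0$.
\end{assumption}

\begin{notation}
Parameters from $K_0$ are not displayed. Thus $\acl(B)$ is the relative algebraic closure of $K_0(B)$ in $K$, and $\dim(a/B)$ is the transcendence degree of $a$ over it. The words \textit{generic} and \textit{independent} refer to $\dim$. The \textit{locus} of $a$ over $B$ is its locus over $\acl(B)$, which is geometrically irreducible. We write $E^a$ for the full algebraic closure of a field $E$.
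\end{notation}

The following properties hold in all perfect bounded pseudo-algebraically closed fields.

\begin{fact}[\cite{Hr,CP,ChH2}]\label{F: PAC}\leavevmode
\begin{enumerate}
\item $K$ has SU-rank $1$ and eliminates $\exists^\infty$. Over $K_0$, model-theoretic algebraic closure and forking independence are the field-theoretic ones. The dimension of a definable set is that of its Zariski closure, and is definable in families.
\item If $E=\acl(E)$, then $E^a=EK_0^a$, and every $K_0$-embedding $E\to K$ is elementary.
\item Every small regular extension of a model $K_1$ embeds in $K$ over $K_1$.
\end{enumerate}
\end{fact}

An \textit{\'etale neighborhood} of $z\in Z(K)$ is an \'etale morphism $U\to Z$ with a $K$-point above $z$. A subset of $Z(K)$ \textit{contains} the neighborhood if it contains the image of $U(K)$. A smooth connected variety with a $K$-point is geometrically irreducible, so it has $K$-points generic over any small set.

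\begin{lemma}\label{L: interior}\leavevmode
\begin{enumerate}
\item Let $D$ be definable over $E=\acl(E)$, and let $z\in D$ be generic over $E$. Then $D$ contains an \'etale neighborhood, defined over $E$, of $z$ in the Zariski closure of $D$.
\item If $D\subset K$ is infinite and type-definable, every element of $K$ has the form $(d_1-d_2)/(d_3-d_4)$ with $d_i\in D$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Since $K$ is perfect, a point lifting to all such neighborhoods is the image of $z$ under an $E$-embedding of $\acl(Ez)$. It lies in $D$ by Fact \ref{F: PAC}(2). Now apply compactness.

(2) By compactness we may assume $D$ is definable. By (1) it contains an \'etale neighborhood of some $d\in\mathbb A^1(K)$. For $c\in K$, the points $d+cT$ and $d+T$ lift to this neighborhood over $K((T))$. By Fact \ref{F: PAC}(3), $K$ is existentially closed in $K((T))$. So $d+ct,d+t\in D$ for some $t\neq0$.
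\end{proof}

The next lemma replaces the semicontinuity of the number of points in a fiber. It is the only place where we need the Galois group to be procyclic.

\begin{lemma}\label{L: counting}
Over a model $K_1$, let $S$ and $T$ be varieties with $S$ smooth, and let $s\in S(K_1)$. For $0\leq i\leq n$, let $Z_i$ be a smooth variety with $\dim(Z_i)=\dim(S)$, let $z_i\in Z_i(K_1)$, and let $(\rho_i,\pi_i):Z_i\to T\times S$ be a morphism with $\pi_i(z_i)=s$. Assume that:
\begin{enumerate}
\item each $\pi_i$ is quasi-finite at $z_i$;
\item the points $\rho_i(z_i)$ are distinct;
\item for $i\geq1$, the map $(\rho_i,\pi_i)$ is unramified at $z_i$.
\end{enumerate}
Then there is $s'\in S(K)$, generic over $K_1$ and lifting to every \'etale neighborhood of $s$ defined over $K_1$, such that
\[
\{\rho_i(z): 0\leq i\leq n,\ z\in Z_i(K)\text{ generic over }K_1,\ \pi_i(z)=s'\}
\]
has at least $n+1$ elements.
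\end{lemma}
\begin{proof}
Let $R$ and $R_i$ be the henselian local rings of $S$ at $s$ and of $Z_i$ at $z_i$, with fraction fields $F$ and $F_i$. By (1) and the equality of dimensions, $R_i$ is a finite extension of $R$. Let $\Sigma_i$ be the finite set of $F$-embeddings $F_i\to F^a$. Each element of $\Sigma_i$ gives a point of $Z_i$, and hence of $T$, with values in the integral closure of $R$ in $F^a$. That ring is local, and the point of $T$ reduces to $\rho_i(z_i)$. So different indices give different points of $T(F^a)$. By (3), so do different elements of the same $\Sigma_i$ when $i\geq1$.

Since $R_i$ lies in a power series ring over $K_1$, the field $F_i$ is regular over $K_1$. Hence $\Delta=\Aut(F^a/FK_1^a)$ is transitive on $\Sigma_i$. Let $\tau_0\in\Aut(F^a/F)$ lift a topological generator of $\operatorname{Gal}(K_1^a/K_1)$. For $\tau\in\Delta\tau_0$, let $N_i(\tau)$ be the number of fixed points of $\tau$ in $\Sigma_i$. With respect to Haar measure on the coset, each element of $\Sigma_i$ is fixed with probability $1/|\Sigma_i|$, so $N_i$ has mean $1$. Therefore
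\[
\min(N_0,1)+N_1+\dots+N_n
\]
has mean greater than $n$. Choose $\tau$ for which it is at least $n+1$.

The fixed field $E$ of $\tau$ meets $K_1^a$ in $K_1$, so it is regular over $K_1$. Embed $E$ in $K$ over $K_1$, and let $s'$ be the image of the tautological point of $S(F)$. The $\tau$-fixed elements of the $\Sigma_i$ give the required points.
\end{proof}

\section{The Setting}

\begin{assumption}\label{A: relic}
\textbf{Until the end of Section \ref{S: field}, fix a smooth curve $C$ over $K_0$, not necessarily connected, and a $K$-relic $\M$ with infinite universe $X\subset C(K)$.} We assume that $\M$ is defined over $K_0$, and that every element of $X(K_0)$ is named in $\M$.
\end{assumption}

Note that $X(K_0)$ is an elementary substructure of $\M$. A formula that divides in $\M$ also divides in $K$, so $\M$ has SU-rank $1$. We write $\aclM$ for its algebraic closure and $\rk$ for its rank, which is additive. The rank of an $\M$-definable set equals its dimension, since both are computed from the quantifier $\exists^\infty$. So $\rk(a/B)$ is the least dimension of a set containing $a$ and $\M$-definable over $B$. In particular,
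\[
\dim(a/B)\leq\rk(a/B).
\]
\textbf{Our main task is to prove the reverse inequality.}

\begin{lemma}\label{L: independence}
If tuples $a,b$ from $X$ are independent over $K_0$, then $\rk(a/b)=\rk(a)$.
\end{lemma}
\begin{proof}
In $K$, take a coheir sequence $(b_i)$ in $\tp(b/K_0)$. It is also a coheir sequence in $\M$, so it is $\M$-independent. As $\tp(a/K_0b)$ does not divide over $K_0$, there is $a'$ with $\tp(a'b_i)=\tp(ab)$ for all $i$. The numbers $\rk(b_i)-\rk(b_i/a')$ are all equal and their sum is at most $\rk(a')$. So they vanish.
\end{proof}

\begin{notation}
We write elements of $X^4$ as $(P,s)$, with $P=(x,y)$ and $s=(a,b)$. For $I\subset X^4$, put $I^s=\{P:(P,s)\in I\}$ and $I_P=\{s:(P,s)\in I\}$. We think of $I^s$ as a plane curve with parameter $s$.
\end{notation}

\begin{definition}\label{D: nonlinear}
Let $I\subset X^4$ be $\M$-definable of dimension $3$, with Zariski closure $Z$. A point of $I$ is \textit{regular} if:
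\begin{enumerate}
\item $I$ contains an \'etale neighborhood of the point in $Z$;
\item the four projections $Z\to C^3$ are \'etale at the point, so that in local coordinates $Z$ is given by a power series $y=\Phi(x,a,b)$;
\item $\Phi_a\Phi_{xb}-\Phi_b\Phi_{xa}\neq0$ at the point.
\end{enumerate}
We call $\M$ \textit{separably non-linear} if, for some such $I$, all generic points are regular. We call $\M$ \textit{non-linear} if, for some such $I$, every $I^s$ has dimension at most $1$ and has infinite intersection with $I^{s'}$ for only finitely many $s'$.
\end{definition}

Condition (3) says that the slope $\Phi_x$ of $I^s$ at $P$ has non-zero derivative as $s$ moves along $I_P$. Equivalently, the slope $-\Phi_a/\Phi_b$ of $I_P$ at $s$ has non-zero derivative as $P$ moves along $I^s$. So it is independent of coordinates and symmetric in $P$ and $s$. The set of regular points contains an \'etale neighborhood of each of its elements.

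\begin{lemma}\label{L: char zero}
In characteristic zero, a non-linear $\M$ is separably non-linear.
\end{lemma}
\begin{proof}
Let $I$ witness non-linearity, with parameters in $K_0$, and let $(P,s)\in I$ be generic. Let $k$ be the minimal field of definition of the locus $B$ of $P$ over $s$. Choose $s'\models\tp(s/kP)$ independent from $s$ over $kP$. Then $P\notin\acl(ss')$, so $I^s\cap I^{s'}$ is infinite and $s'\in\acl(s)$. It follows that $s\in\acl(k)$. As $\dim(s)=2$, the curve $B$ is not vertical and $y\notin\acl(x)$. So $Z$ is locally given by $y=\Phi(x,a,b)$.

If (3) failed, then $\Phi_x$ would be algebraic over $P$. Differentiating along $B$, so would all higher derivatives in $x$. Then $s\in\acl(k)\subset\acl(P)$, which is false. So (3) holds. This prevents $\Phi_x$, $\Phi_a$ and $\Phi_b$ from vanishing identically, which gives (2). Finally, (1) is Lemma \ref{L: interior}.
\end{proof}

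\begin{assumption}
\textbf{Until the end of Section \ref{S: field}, $\M$ is separably non-linear, witnessed by a set $I$ defined over $K_0$.} Deleting a definable set of non-generic points, we assume that any three coordinates of a point of $I$ leave finitely many choices for the fourth.
\end{assumption}

\begin{lemma}\label{L: pseudoplane}\leavevmode
\begin{enumerate}
\item Let $(P,s)\in I$ be generic. Then $s$ is algebraic over the field of definition of the locus of $P$ over $s$. The same holds with $P$ and $s$ exchanged.
\item Let $\dim(P)=2$. Then $I_P\cap I_Q$ is infinite for only finitely many $Q$, and $P\in\aclM(Q)$ for each of them.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $k$ be this field. The slope of the locus at $P$ lies in $k(P)$, so $s\in\acl(kP)$ by condition (3). Since $P$ and $s$ are independent over $k$, we get $s\in\acl(k)$.

(2) Choose $s\in I_P\cap I_Q$ outside $\acl(PQ)$. Its locus is defined over both $\acl(P)$ and $\acl(Q)$. By (1), $P\in\acl(Q)$. So $\dim(Q)=2$ and $Q\in\acl(P)$. This gives the finiteness. Applying the finiteness statement to $Q$ gives $P\in\aclM(Q)$.
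\end{proof}

\begin{notation}\label{N: base}
Choose a generic point $e=(P_0,s_0)=(o,y_0,a_0,b_0)$ of $I$, and then enlarge $K_0$ to contain it. Thus $e$ is regular, and $I_{P_0}\cap I_Q$ is finite for all but finitely many $Q$. Put
\[
A=\{s:(P_0,s)\text{ is a regular point of }I\}.
\]
The set $A$ lies in the curve $\{s:(P_0,s)\in Z\}$ and contains an \'etale neighborhood, in that curve, of each of its points. The two coordinates of a point of $A$ are interalgebraic in $\M$.
\end{notation}

\section{Generic Incidences}\label{S: incidences}

In this section we show that the curves through a generic point display every behavior that generic curves display. For algebraically closed fields this follows from stationarity. In general it needs an argument, because $P$ and $s$ are dependent and the independence theorem does not apply to them.

\begin{lemma}\label{L: mixing}
Let $K_1$ be a model, and let $(P,s)\in I$ be generic over $K_1$. Let $P'\models\tp(P/K_0)$ be generic over $K_1$. Then there is $s'\in I_{P'}\setminus\acl(K_1P')$ with $\tp(s'/K_1)=\tp(s/K_1)$.
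\end{lemma}
\begin{proof}
Consider the perfect fields $F_0=K_1\acl(P)$ and $F=\acl(K_1s)\acl(Ps)$.

\begin{claim} $F$ is a regular extension of $F_0$.
\end{claim}
\begin{proof}
We work in a large algebraically closed field. Let $\xi\in F$ be algebraic over $F_0$. Choose an automorphism over $K_1(P)^a$ which moves $s$ to a point $s_2$ independent from $s$ over $K_1(P)$. Then $P$ is algebraic over $K_0(s,s_2)$. Otherwise the loci of $P$ over $s$ and over $s_2$ would agree, and $s_2$ would be algebraic over $s$ by Lemma \ref{L: pseudoplane}(1). So $\dim(s,s_2/K_1)=4$, and the fields
\[
E_0=K_1^a,\qquad E_1=K_0(s)^a,\qquad E_2=K_0(s_2)^a
\]
are independent over $K_0^a$. We have $\xi\in(E_0E_1)^a(E_1E_2)^a$. Applying the automorphism to $F$, we also have $\xi\in N:=(E_0E_2)^a(E_1E_2)^a$.

Now $(E_0E_1)^a\cap N=E_0E_1$. This standard fact is proved by specializing $E_2$ into $K_0^a$; see \cite[Remark 1.9]{ChH}. So $(E_0E_1)^a$ and $N$ are linearly disjoint over $E_0E_1$, and thus $\xi\in E_0(E_1E_2)^a$. This last field is regular over $E_0K_0(P)^a$, which equals $F_0K_0^a$ by Fact \ref{F: PAC}(2). Hence $\xi\in F_0K_0^a\cap K=F_0$.
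\end{proof}

The fields $K_1$ and $\acl(P)$ are linearly disjoint over $K_0$, and likewise for $P'$. So $P\mapsto P'$ extends to a $K_1$-embedding $F_0\to K$. By the claim and Fact \ref{F: PAC}(3), it extends further to $F$. Let $s'$ be the image of $s$. By Fact \ref{F: PAC}(2), the types of $s$ over $K_1$ and of $(P,s)$ over $K_0$ are both preserved.
\end{proof}

The point of the next statement is that $P$ is only assumed generic over $v$ in the sense of $\M$.

\begin{corollary}\label{C: mixing}
Let $D\subset X^2$ be $\M$-definable over $v$, and let $K_1$ be a model containing $v$. Let $(P,s)\in I$ be generic over $K_0$, with $\rk(P/v)=2$. If $D$ contains a realization of $\tp(s/K_0)$ which is generic over $K_1$, then $I_P\cap D$ is infinite.
\end{corollary}
\begin{proof}
Let $\Theta_v=\{Q:I_Q\cap D\text{ is infinite}\}$, an $\M$-definable set. By Lemma \ref{L: mixing}, whether a point generic over $K_1$ lies in $\Theta_v$ depends only on its type over $K_0$. By compactness, $\Theta_v$ agrees with a $K_0$-definable set $\Theta$ outside a set of dimension at most $1$. As $K_0\prec K$, the same is true of $\Theta_{v_0}$ for some tuple $v_0$ from $X(K_0)$.

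The realization in the hypothesis extends to a realization $(P',s')$ of $\tp(P,s/K_0)$ which is generic over $K_1$. Then $P'\in\Theta_v$, so $P'\in\Theta$, and so $P\in\Theta$. Since $\dim(P)=2$, we get $P\in\Theta_{v_0}$. Finally, the symmetric difference of $\Theta_v$ and $\Theta_{v_0}$ is $\M$-definable over $v$ and has dimension at most $1$. It therefore omits $P$.
\end{proof}

\section{The Limit Theorem}

\begin{definition}
A \textit{germ} is given by a connected \'etale neighborhood $t:(U,o')\to(C,o)$ and a morphism $f:U\to C$, both over $K$, up to shrinking $U$. We write $f(o)$ for $f(o')$. For a finite tuple $u$ from $X$, the germ is \textit{visible over $u$} if $U$ can be chosen so that every generic $z\in U(K)$ satisfies
\[
t(z),f(z)\in X\qquad\text{and}\qquad f(z)\in\aclM(u,t(z)).
\]
\end{definition}

Here $z$ is generic over a model containing $u$ and defining $U,t,f$. Germs are points of $C$ over a henselian local ring, so the implicit function theorem applies to them.

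\begin{lemma}\label{L: germs}\leavevmode
\begin{enumerate}
\item The identity germ and the constants in $\aclM(u)$ are visible over $u$.
\item Suppose four germs form an arc in $Z$ whose value at $o$ is a regular point. If three of them are visible over $u$, then so is the fourth.
\item Let $f$ and $h$ be visible over $u$, with $f(o)=o$ and $f'(o)\neq0$. Then $h\circ f$ and $f^{-1}$ are visible over $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $e$ is regular, $X$ contains an \'etale neighborhood of $o$. This gives (1). For (2), shrink $U$ until the arc lifts to an \'etale neighborhood contained in $I$, and recall that each coordinate of a point of $I$ is $\M$-algebraic over the others. For (3), take a fiber product of neighborhoods for the composition, and use exchange in $\M$ for the inverse.
\end{proof}

For $s\in A$, let $\eta_s$ be the germ with $\eta_s(o)=y_0$ and $(t,\eta_s(t),s)\in Z$. Put
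\[
g_s=\eta_{s_0}^{-1}\circ\eta_s,\qquad\lambda(s)=g_s'(o)\in K^\times .
\]
Then $g_s$ fixes $o$, and is visible over $s$ by two applications of Lemma \ref{L: germs}(2). The function $\lambda$ is rational over $K_0$, satisfies $\lambda(s_0)=1$, and is \'etale at each point of $A$ by regularity.

\begin{lemma}\label{L: slopes}
Let $\Lambda(u)$ be the set of derivatives $f'(o)$ of germs $f$ that fix $o$ and are visible over $u$. Then $\Lambda(u)$ is a subfield of $K$ containing $K_0$.
\end{lemma}
\begin{proof}
Products and inverses come from Lemma \ref{L: germs}(3). Given two such germs $f_1,f_2$, define germs $\beta,\eta,h$ successively by requiring that
\[
(f_2,y_0,a_0,\beta),\qquad(f_1,\eta,a_0,\beta),\qquad(h,\eta,a_0,b_0)
\]
be arcs in $Z$ through $e$. They are visible over $u$. Differentiating $y=\Phi(x,a,b)$ gives $h'(o)=f_1'(o)-f_2'(o)$. So $\Lambda(u)$ is a field. It contains $\lambda(s)$ for all $K_0$-points $s$ of $A$, and these generate $K_0$ by Lemma \ref{L: interior}(2) and elementarity.
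\end{proof}

We now come to the main technical result.

\begin{theorem}\label{T: limit}
Let $f$ be visible over $u$, and suppose that $f(o)$ is a coordinate of a regular point. Then $f(o)\in\aclM(u)$.
\end{theorem}
\begin{proof}
Call $c\in X$ \textit{bad} if $c=f(o)\notin\aclM(u)$ for some $u$ and some $f$ visible over $u$. Such an $f$ is non-constant, and $c\notin K_0$. Suppose a coordinate $c$ of a regular point is bad, witnessed by $f$ and $u$.

Among the regular points having $c$ in that position, choose one of dimension $2$ over $uc$. It is a generic point $(x,y,a,b)$ of $I$. Let $c'$ be another of its coordinates, and let $d$ be the remaining pair. Lemma \ref{L: germs}(2), applied to $f$ and the constants $d$, gives a germ visible over $ud$ with value $c'$. As $d$ is generic over $uc$, we have $c\notin\aclM(ud)$, and so $c'\notin\aclM(ud)$. Thus all four coordinates are bad.

\textbf{Put $P=(x,y)$, and fix witnesses $(f_1,u_1)$ for $x$ and $(f_2,u_2)$ for $y$.} Applying automorphisms of $K$, we may assume $u_1x$ and $u_2y$ are independent. From now on let $u=u_1u_2$. By Lemma \ref{L: independence}, $\rk(P/u)=2$.

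Let $k$ be a model containing $u,P$ and defining $f_1,f_2$. Choose $w\in A$ generic over $k$, and put $v=uw$. Then $\rk(P/v)=2$. Consider the arc
\[
\gamma=(f_1,f_2\circ g_w):U\to C^2,\qquad\gamma(o)=P.
\]

\begin{claim}\label{Cl: Y}
There is a one-dimensional set $Y\subset X^2$, $\M$-definable over $v$, which contains $\gamma(z)$ for all generic $z\in U(K)$, and such that $w\in\aclM(uQ)$ for all $Q\in Y$.
\end{claim}
\begin{proof}
If $\gamma(U)$ lay in a curve defined over $k$, the germ $g_w$ would be algebraic over the function field of $C$ over $k$. It would then have finitely many conjugates over $k$, whereas $\lambda(w)$ is transcendental over $k$. So for generic $z$, the point $Q=\gamma(z)$ has $\dim(Q/k)=2$, and hence $\rk(Q/u)=2$. By visibility, $\rk(Q/uw)\leq1$. Since $\rk(w/u)=1$, additivity gives $w\in\aclM(uQ)$. Now apply compactness.
\end{proof}

Note that $P\notin Y$. If $s\in I_P\setminus\acl(vP)$, then $(P,s)$ is generic in $I$. Moreover $Y\cap I^s$ is finite, since a common curve would give $s\in\acl(v)$ by Lemma \ref{L: pseudoplane}(1). \textbf{Fix such an $s$ for which $n=|Y\cap I^s|$ is as large as possible,} and write $Y\cap I^s=\{Q_1,\dots,Q_n\}$.

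\begin{claim}\label{Cl: generic}
Each $Q_i$ is generic in $Y$ over $v$, and $(Q_i,s)$ is generic in $I$.
\end{claim}
\begin{proof}
If $Q_i\in\acl(v)$, then $s\notin\acl(PQ_i)$, so $I_P\cap I_{Q_i}$ is infinite. By Lemma \ref{L: pseudoplane}(2), $P\in\aclM(Q_i)$. This gives $\rk(P/v)\leq1$, a contradiction.

For the second statement we need $Q_i\notin\acl(s)$. Since $w\notin\acl(uP)$ and $s$ is independent from $v$ over $P$, we have $w\notin\acl(uPs)$. But $w\in\acl(uQ_i)$ by Claim \ref{Cl: Y}.
\end{proof}

Put $Q_0=P$ and $U_0=U$, mapping to $C^2$ by $\gamma$. For $i\geq1$, let $U_i$ be a smooth \'etale neighborhood of $Q_i$, in the closure of $Y$, which is contained in $Y$. For $i\geq0$, let $W_i\to Z$ be an \'etale neighborhood of the regular point $(Q_i,s)$ which is contained in $I$ and smooth over the first factor $C^2$. Then $Z_i=U_i\times_{C^2}W_i$ is a smooth surface, with a map
\[
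(\rho_i,\pi_i):Z_i\to C^2\times C^2
\]
and a $K$-point $z_i$ above $(Q_i,s)$. For $i\geq1$ this map is unramified.

Each $\pi_i$ is quasi-finite at $z_i$. Otherwise the locus of $Q_i$ over $s$ would be a component of the closure of $Y$, and Lemma \ref{L: pseudoplane}(1) would give $s\in\acl(v)$.

Apply Lemma \ref{L: counting} over a model $K_1$ containing all these data. We obtain a point $s'$, generic over $K_1$, in the $\M$-definable set
\[
D=\{r\in X^2:|Y\cap I^r|>n\}.
\]
By Lemma \ref{L: interior}(1), $s'$ realizes $\tp(s/K_0)$. So $I_P\cap D$ is infinite by Corollary \ref{C: mixing}. This contradicts the maximality of $n$.
\end{proof}

\section{Comparing the Two Dimensions}

We apply Theorem \ref{T: limit} twice. The first application recovers tangency, and the second recovers arbitrary algebraic relations between slopes.

\begin{lemma}\label{L: tangency}
If $s\in A$ and $\lambda(s)\in\Lambda(u)$, then $s\in\aclM(u)$.
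\end{lemma}
\begin{proof}
Let $f$ be visible over $u$, with $f(o)=o$ and $f'(o)=\lambda(s)$. Then $\eta=\eta_{s_0}\circ f$ is visible over $u$ and tangent to $\eta_s$. In local coordinates centered at $o$ and $y_0$, consider the equation
\[
\frac{\eta_r(t)-\eta(t)}{t}=0,
\]
where $r$ varies near $s$ on the curve $\{r:(P_0,r)\in Z\}$. At $t=0$ it reads $\lambda(r)=\lambda(s)$, of which $r=s$ is a simple root. By Hensel's lemma it is solved by a pair of germs $r(t)$ with $r(o)=s$.

On a small enough neighborhood, $r(z)\in I_{P_0}\cap I_{(t(z),\eta(z))}$. For generic $z$ this set is finite, by Notation \ref{N: base}. So both coordinates of $r$ are visible over $u$, and Theorem \ref{T: limit} applies.
\end{proof}

\begin{proposition}\label{P: on A}
For all $s_1,\dots,s_n\in A$ we have $\rk(s_1,\dots,s_n)=\dim(s_1,\dots,s_n)$.
\end{proposition}
\begin{proof}
It suffices to show that a minimal algebraically dependent tuple is dependent in $\M$. Let $G\in K_0[T_1,\dots,T_n]$ be the irreducible polynomial vanishing at $(\lambda(s_1),\dots,\lambda(s_n))$. As $K_0$ is perfect, some partial derivative of $G$ is non-zero at this point, say the last. Put $u=(s_1,\dots,s_{n-1})$.

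Let $h=(\alpha,\beta)$ be the pair of germs for which $(t,y_0,\alpha,b_0)$ and $(o,y_0,\alpha,\beta)$ are arcs in $Z$ through $e$. These germs are non-constant and visible over $\emptyset$, and $h(o)=s_0$. By Hensel's lemma there is an arc $r(t)$ on the curve $\{r:(P_0,r)\in Z\}$, with $r(o)=s_n$, such that
\[
\lambda(h(t))=1+G\bigl(\lambda(s_1),\dots,\lambda(s_{n-1}),\lambda(r(t))\bigr).
\]

Let $z$ be generic in a small enough neighborhood, so that $h(z),r(z)\in A$. By Lemma \ref{L: slopes}, $\lambda(h(z))\in\Lambda(u,r(z))$. By Lemma \ref{L: tangency}, $h(z)\in\aclM(u,r(z))$. Since $h(z)\notin\aclM(u)$, exchange gives
\[
r(z)\in\aclM(u,h(z))\subset\aclM(u,t(z)).
\]
Thus $r$ is visible over $u$. By Theorem \ref{T: limit}, $s_n\in\aclM(u)$.
\end{proof}

To move beyond $A$, call $x\in X$ \textit{linked} if the following holds. For every small $B$ there is a model $K_1$, independent from $Bx$ over $K_0$, such that $x$ is $\M$-interalgebraic over $X(K_1)$ with an element of $A$. Elements of $X(K_0)$ are trivially linked.

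\begin{corollary}\label{C: linked}
We have $\rk(\bar x)=\dim(\bar x)$ for every tuple $\bar x$ of linked elements.
\end{corollary}
\begin{proof}
Choosing models successively, we find a single $K_1$, independent from $\bar x$, over which $\bar x$ is $\M$-interalgebraic with a tuple from $A$. Proposition \ref{P: on A} holds with $K_1$ in place of $K_0$. So $\rk(\bar x/X(K_1))=\dim(\bar x/K_1)=\dim(\bar x)$. Now use Lemma \ref{L: independence}.
\end{proof}

\begin{lemma}\label{L: type}
There is a non-algebraic complete $1$-type $p$ of $\M$ all of whose realizations are linked.
\end{lemma}
\begin{proof}
Take a non-algebraic $(a,b)\in A$, and let $p=\tp_\M(a)$. Choose a generic point of $I$ of the form $(P,a,b')$. Let $a_1\models p$, and let $B$ be small. Choose $(a_2,b_2)\models\tp(a,b/K_0)$ independent from $Ba_1$. It lies in $A$.

By the independence theorem \cite{KP} in $\M$, over the model $X(K_0)$, there is $Q=(x,y)$ with $\rk(Q/a_1a_2)=2$ and $\tp_\M(Qa_i)=\tp_\M(Pa)$ for $i=1,2$. We may realize its type so that $\dim(Q/Ba_1a_2)=2$. Choose $c_i$ with $(Q,a_i,c_i)\in I$, and put $d=(x,c_1,c_2)$. Then $a_1$, $y$ and $a_2$ are $\M$-interalgebraic over $d$. It follows that $\dim(d/Ba_1)=3$, so $d$ lies in a model independent from $Ba_1$.
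\end{proof}

\section{The Proof of Theorem \ref{T: trichotomy}}\label{S: field}

In this section, a \textit{Frobenius power} is a map $x\mapsto x^q$, where $q$ is an integer power of the characteristic, or $q=1$ in characteristic zero. The \textit{geometry} of a field extension is the set of its transcendental elements modulo interalgebraicity, equipped with algebraic dependence.

\begin{fact}[{\cite[Theorem 4.2]{Gi}}, extending \cite{EH}]\label{F: geometry}
Let $K/K_0$ and $L/L_0$ be extensions of perfect fields of transcendence degree at least $5$, with $K_0$ and $L_0$ relatively algebraically closed. Then every isomorphism between their geometries is induced by a field isomorphism $K\to L$ taking $K_0$ onto $L_0$.
\end{fact}

We also need two known lemmas, from \cite{Zie} and \cite{EH} respectively. We recall the short proofs.

\begin{lemma}\label{L: cosets}\leavevmode
\begin{enumerate}
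\item Let $a,b$ be points of a commutative algebraic group over $K_0$, with $a,b,a+b$ pairwise independent. Then the loci of $a$ and $b$ are cosets of the same connected algebraic subgroup.
\item Let $x,y,x',y'\in K$ with $\dim(x,y)=2$. Suppose the entries of
\[
j(x,y):=(x,\ y,\ x+y,\ xy,\ xy+y)
\]
are interalgebraic with the corresponding entries of $j(x',y')$. Then $(x',y')$ is the image of $(x,y)$ under a Frobenius power.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The three loci $V_a,V_b,V_{a+b}$ have the same dimension. So $V_a+c=V_{a+b}$ for all $c\in V_b$. Hence $V_b-V_b$ stabilizes $V_a$, and the result follows by comparing dimensions.

(2) Apply (1) to $(x,x')$ and $(y,y')$, in both $\mathbb G_a^2$ and $\mathbb G_m^2$. The locus of $(x,x')$ is then a monomial curve and an additive coset. So it is $x'=cx^q$ for a Frobenius power. The locus of $(y,y')$ is of the same kind and is a coset of the same subgroup, so $y'=cy^q$. Now apply (1) to $(x+1,x'+1)$ and $(y,y')$ in $\mathbb G_m^2$. This gives $cx^q+1=c_1(x+1)^q$ for a constant $c_1$, so $c=1$.
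\end{proof}

\begin{proposition}\label{P: isomorphism}
Let $(K,K_0)$ and $(L,L_0)$ be as in Assumption \ref{A: field}. Let $W$ and $W'$ be infinite sets of points on curves, type-definable over $K_0$ and $L_0$. Let $\phi:W\to W'$ be a bijection preserving the dimensions of tuples. Then there is a field isomorphism $\sigma:K\to L$ with $\sigma(K_0)=L_0$ and $\acl(\sigma a)=\acl(\phi a)$ for all $a\in W$. It is unique up to a Frobenius power.
\end{proposition}
\begin{proof}
We extend $\phi$ to the geometries by the three lines argument of \cite{IM}. Let $x\in K\setminus K_0$. Say that a tuple $a$ from $W$ \textit{covers} $x$ if $x\in\acl(a)$. Such tuples exist by Lemma \ref{L: interior}(2).

Take covers $a_1,a_2,a_3$ which are independent over $x$. The dimension of $\phi a_3$ drops by exactly one over each of $\phi a_1$, $\phi a_2$ and $\phi(a_1a_2)$. So the field of definition of its locus over $\phi(a_1a_2)$ lies in $\acl(\phi a_1)\cap\acl(\phi a_2)$. This intersection has dimension at most one. Hence it equals $\acl(x')$ for some $x'\in L\setminus L_0$, and $x'\in\acl(\phi a_3)$.

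Now let $a$ be any cover. Choose covers $a_3,a_4$ independent over $x$ from each other and from $a_1a_2a$. Then $x'\in\acl(\phi a_3)\cap\acl(\phi a_4)$, and the triple $a_3,a_4,a$ shows that $x'\in\acl(\phi a)$. So $x\mapsto x'$ is well defined up to interalgebraicity. The same construction for $\phi^{-1}$ gives its inverse.

Given $x_1,\dots,x_n$, choose covers $a_i$, each independent from all the other data over $x_i$. Put $d=\sum_i(\dim(a_i)-1)$. Then
\[
\dim(\bar x)+d=\dim(\bar a)=\dim(\phi\bar a)\leq\dim(\bar x')+d.
\]
By symmetry we have an isomorphism of geometries, and Fact \ref{F: geometry} gives $\sigma$. Any $\sigma$ as in the statement induces this same isomorphism, so uniqueness follows from Lemma \ref{L: cosets}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T: trichotomy}]
We may pass to an elementary extension, discard finitely many points, and keep only the relation $I$ and the constants. By Lemma \ref{L: char zero}, we are then in the setting above. Let $W$ be the set of realizations of the type in Lemma \ref{L: type}. By Corollary \ref{C: linked}, each $\gamma\in\Aut(\M)$ preserves dimensions of tuples from $W$. So Proposition \ref{P: isomorphism} attaches to it an automorphism $\sigma_\gamma$ of $K$.

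Say that a tuple from $W$ \textit{codes} an independent pair $(x,y)$ if the algebraic closure of each entry of $j(x,y)$ is the intersection of the algebraic closures of two specified subtuples. Every such pair has a code, made of independent covers. Fix a pair $(x,y)$ with a code $b$. If $\gamma$ fixes $b$, then $\sigma_\gamma$ acts on $y$ by a Frobenius power, by Lemma \ref{L: cosets}(2). Normalize it so that $\sigma_\gamma(y)=y$. Then $\gamma\mapsto\sigma_\gamma$ is a homomorphism on $\Gamma=\Aut(\M/b)$.

Choose $z\in K\setminus\acl(b)$ and a code $c$ for $(z,y)$. Let $R=\Gamma c$ be the set of realizations of $\tp_\M(c/b)$. For $c'=\gamma c$, we claim that $\sigma_\gamma(z)$ is the only $z'\in K$ for which the entries of $j(z',y)$ are algebraic over the specified subtuples of $c'$. Indeed, such a $z'$ lies in $\acl(\sigma_\gamma z)$. It is not in $K_0$, because $y\notin\acl(\sigma_\gamma(z)+y)$. So Lemma \ref{L: cosets}(2) applies to $(\sigma_\gamma z,y)$ and $(z',y)$, and proves the claim.

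Thus $f(\gamma c)=\sigma_\gamma(z)$ defines a function $R\to K$. Algebraicity is witnessed by formulas, so by compactness $f$ is the restriction of a function definable in $K$ over $K_0by$. Its image is infinite, as it contains all conjugates of $z$ over $K_0by$. Also $f(\gamma c')=\sigma_\gamma f(c')$.

It follows that any polynomial relation over $\mathbb Z$ between values of $f$ is both relatively $K$-definable and $\Gamma$-invariant on $R$. It is therefore relatively $\M$-definable over $b$. Apply this to the finitely many relations that express well-definedness, equality, addition and multiplication of the fractions
\[
\frac{f(c_1)-f(c_2)}{f(c_3)-f(c_4)}.
\]
By compactness, these relations remain $\M$-definable on some $\M$-definable set containing $R$. By Lemma \ref{L: interior}(2), the fractions exhaust $K$. This is the required interpretation.
\end{proof}

\section{The Proofs of Theorems \ref{T: finite} and \ref{T: admissible}}

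\subsection{The Relic of a Jacobian}
Let $(\overline C,\m)$ be a curve with modulus over $K_0$, with $g=\dim(J)\geq2$. \textbf{Let $\M$ have universe $C(K)$, names for the points of $C(K_0)$, and all relations $\sum n_ix_i=0$ in $J$ with $n_i\in\mathbb Z$.} We first show that $\rk=\dim$ on all of $\M$.

\begin{fact}[{\cite[Chapter V]{Se}}]\label{F: rosenlicht}
Pullback identifies the invariant differentials on $J$ with $V=H^0(\overline C,\Omega(\m))$. The sum map $\operatorname{Sym}^gC\to J$ is birational, and it is \'etale at every divisor $E$ with $V(-E)=0$.
\end{fact}

Here $V(-E)$ is the subspace of forms vanishing on $E$.

\begin{lemma}\label{L: geometry}
Over an algebraic closure, the following hold.
\begin{enumerate}
\item For generic $z_1,\dots,z_{g-1}\in C$ we have $V(-2z_1-z_2-\dots-z_{g-1})=0$.
\item The closure of $C$ in $J$ is not stable under any non-zero translation.
\end{enumerate}
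\end{lemma}
\begin{proof}
(1) It suffices to show that the morphism $\overline C\to\mathbb P^{g-1}$ defined by $V$ is separable onto its image. If $\deg\m\geq3$, it is an embedding. Otherwise $\Omega(\m)$ has degree $2g-2$ and $\overline C$ has positive genus. The morphism is then birational onto its image or of degree two onto a rational curve. In the second case it is separable, since $\overline C$ is not rational.

(2) Suppose $n$ is such a translation. For independent generic $x,y\in C$, the divisors $\{x+n,y\}$ and $\{x,y+n\}$ have the same sum in $J$. Adding $g-2$ generic points and using birationality, they are equal. So $n=0$.
\end{proof}

\begin{lemma}\label{L: generation}
Every element of $J(K)$ is a sum of differences $x-y$, where each of $x$ and $y$ is a generic point of $C(K)$.
\end{lemma}
\begin{proof}
It suffices to treat a generic $a\in J(K)$. The sum map $\pi:C^g\to J$ and its translate $\pi+a$ are generically Galois, with geometric Galois group $S_g$. By Fact \ref{F: rosenlicht} and Lemma \ref{L: geometry}(1), the image of the diagonal $x_1=x_2$ is a divisor along which the inertia group of $\pi$ is generated by a transposition. As $a$ is generic, $\pi+a$ is unramified along this divisor.

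The conjugates of a transposition generate $S_g$. So the two covers are geometrically linearly disjoint, and their fiber product has a geometrically irreducible component dominating both. A generic $K$-point of that component gives $\sum x_i=a+\sum y_i$.
\end{proof}

In particular, for any model $K_1$, linear equations with a constant term in $J(K_1)$ are $\M$-definable over $C(K_1)$.

\begin{proposition}\label{P: jacobian}
After enlarging $K_0$, the relic $\M$ is separably non-linear, and $\rk=\dim$ on all tuples from $C(K)$.
\end{proposition}
\begin{proof}
Let $k$ be the present $K_0$. Take a point $(x,y,a,b,z_1,\dots,z_{g-1})$ of $C(K)^{g+3}$ generic over $k$, and add $w=x+y+\sum z_i-a-b$ to $K_0$. Let $\widetilde Z\subset C^{g+3}$ be given by
\[
x+y+z_1+\dots+z_{g-1}=a+b+w,
\]
and let $I$ be the projection of $\widetilde Z(K)$ to the coordinates $(x,y,a,b)$.

Since $w$ is generic in $J$ over $k$, the variety $\widetilde Z$ has pure dimension $3$, and the generic point of each component is generic in $C^{g+3}$ over $k$. At such a point, any $g$ of the tangent lines to $C$ span the Lie algebra of $J$. So $\widetilde Z$ is there \'etale over any three coordinates. The point we started with is a smooth $K$-point, so $\dim(I)=3$. Every generic point of $I$ lifts to a generic point of $\widetilde Z$, and hence satisfies (1) and (2) of Definition \ref{D: nonlinear}.

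For (3), let $\omega\in V\otimes k(\bar z)$ be a non-zero form vanishing at the $z_i$. Evaluating forms in local coordinates, the tangent space of $Z$ is
\[
\omega(x)\,dx+\omega(y)\,dy=\omega(a)\,da+\omega(b)\,db.
\]
So $\Phi_a/\Phi_b=\omega(a)/\omega(b)$. Let $\partial$ be differentiation with respect to $x$ along $\widetilde Z$, with $a$ and $b$ fixed. It preserves the field $k(x,y,\bar z)$, and $\partial z_1\neq0$. Let $\partial\omega$ be obtained by applying $\partial$ to the coefficients of $\omega$. Differentiating $\omega(z_1)=0$ gives
\[
(\partial\omega)(z_1)+\omega'(z_1)\,\partial z_1=0.
\]
By Lemma \ref{L: geometry}(1), $\omega'(z_1)\neq0$. So $\partial\omega/\omega$ is a non-constant function on $C$, defined over $k(x,y,\bar z)$. It takes different values at the independent generic points $a$ and $b$. This says that $\partial(\Phi_a/\Phi_b)\neq0$, which is (3).

By Corollary \ref{C: linked}, it remains to see that every generic $x\in C(K)$ is linked. Given $B$, choose $(a,b)\in A$ and $\bar z\in C(K)^{g-1}$ with $(a,\bar z)$ generic over $Bx$. Then $w_1=x+a+\sum z_i$ is generic in $J$ over $Bx$. So $w_1$ lies in a model $K_1$ independent from $Bx$. By Fact \ref{F: rosenlicht}, the equation defining $w_1$ makes $x$ and $a$ interalgebraic in $\M$ over $C(K_1)$.
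\end{proof}

\subsection{From the Field to the Curve}

\begin{proof}[Proof of Theorem \ref{T: admissible}]
Let $\phi:J(K)\to J'(L)$ be an abstract isomorphism. First assume that the two-sorted structure $(K,L,\phi)$ is a monster model. Let $(K_0,L_0)$ be a small elementary substructure over which Proposition \ref{P: jacobian} holds for both curves.

The map $\phi$ is an isomorphism between the two relics. It therefore preserves $\rk$, and so it preserves $\dim$. Let $\sigma:K\to L$ be given by Proposition \ref{P: isomorphism}. \textbf{Identify $K$ with $L$ using $\sigma$.} Then $\phi(x)$ is interalgebraic with $x$ for all $x\in C(K)$.

The same holds for all $a\in J(K)$. Indeed, by Lemma \ref{L: generation} we can express $a$ through a tuple $c_1$ from $C(K)$, and again through a copy $c_2$ independent from $c_1$ over $a$. Then $\phi(a)\in\acl(c_1)\cap\acl(c_2)=\acl(a)$. The same argument applies to $\phi^{-1}$. In particular, $\dim(J')=g$.

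Apply Lemma \ref{L: cosets}(1) to $(a,\phi a)$ and $(b,\phi b)$, for independent generic $a,b\in J(K)$. We obtain a connected subgroup $H\leq J\times J'$, of dimension $g$ and finite over both factors. It does not depend on $a$ or $b$, since any two generics are independent from a common third. As every element is a sum of two generics,
\begin{equation}\label{E: coset}
\text{each point $(a,\phi a)$ lies in a coset of $H$ defined over $K_0$.}
\end{equation}

Fix a generic $x\in C(K)$, and let $B\subset C\times C'$ be the locus of $(x,\phi x)$. It lies in a coset of $H$. Two geometric points of $B$ above $x$ differ by an element of the finite kernel of $H\to J$. This element stabilizes the closure of $C'$, so it is zero by Lemma \ref{L: geometry}(2). Hence $B\to C$ is purely inseparable, and by symmetry so is $B\to C'$. Changing $\sigma$ by a Frobenius power, we may assume $B$ is the graph of an isomorphism $\overline C\to\overline C{}'$ over $K_0$. \textbf{Identify the two curves using this isomorphism.}

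The forms in $V$ and in $V'$ are now all pullbacks of invariant forms on $H$. So $\dim(V+V')\leq g$, and $V=V'$. Since $\deg\m\neq1$, the modulus $\m$ is the least common bound for the poles of the forms in $V$, and likewise for $\m'$. So $\m=\m'$ and $J=J'$. The two embeddings of the curve differ by a translation $n\in J(K_0)$, that is, $C'=C+n$. As the differences of points of $B$ generate the diagonal, $H$ is the diagonal.

Let $y\in C(K)$ be any generic point. By \eqref{E: coset}, $\phi(y)=y+n_y$ with $n_y\in J(K_0)$. Since $\phi(y)\in C+n$, Lemma \ref{L: geometry}(2) gives $n_y=n$. So $\phi$ fixes all differences of generic points of $C(K)$. By Lemma \ref{L: generation}, $\phi$ is the identity. Undoing the identifications, $\phi$ is geometric.

It remains to descend from the monster model. Let $r$ be a non-constant rational function on $C$. We have shown that $\sigma(r(x))=r'(\phi x)$ for some rational function $r'$ on $C'$. By Lemma \ref{L: interior}(2), $\sigma$ is therefore definable with parameters in $(K,L,\phi)$. The isomorphism of curves is also given by finitely many parameters. That some choice of these parameters exhibits $\phi$ as geometric is a first-order statement, so it holds in the original structure.
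\end{proof}

\begin{proof}[Proof of Theorem \ref{T: finite}]
Suppose that for some $g$ there are non-geometric abstract isomorphisms $\phi_i:J_i(\F_{q_i})\to J_i'(\F_{q_i'})$ with $q_i\to\infty$. The genera are at most $g$, and the degrees of the moduli are at most $g+1$. Since $|C_i(\F_{q_i})|=|C_i'(\F_{q_i'})|$, the Weil bound gives $q_i'\to\infty$.

The curves with modulus, their generalized Jacobians and the embeddings vary in finitely many algebraic families. So a non-principal ultraproduct of the $\phi_i$ is an abstract isomorphism between curves with modulus over two pseudofinite fields. By Theorem \ref{T: admissible} it is geometric, and by the last paragraph of that proof this is witnessed by a first-order statement. By \L o\'s's theorem, some $\phi_i$ is geometric, a contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BKT} F. Bogomolov, M. Korotiaev and Yu. Tschinkel, \emph{A Torelli theorem for curves over finite fields}, Pure Appl. Math. Q. 6 (2010).
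\bibitem{BV1} J. Booher and J. F. Voloch, \emph{Recovering algebraic curves from $L$-functions of Hilbert class fields}, Res. Number Theory 6 (2020).
\bibitem{BV2} J. Booher and J. F. Voloch, \emph{Recovering affine curves over finite fields from $L$-functions}, Pacific J. Math. 314 (2021).
\bibitem{Ca} B. Castle, \emph{Zilber's restricted trichotomy in characteristic zero}, J. Amer. Math. Soc. 37 (2024).
\bibitem{CDH} B. Castle, I. Dan-Cohen and A. Hasson, \emph{A curve and its abstract generalized Jacobian}, arXiv:2605.09155.
\bibitem{CH} B. Castle and A. Hasson, \emph{Reconstructing abelian varieties via model theory}, arXiv preprint, 2025.
\bibitem{CHY} B. Castle, A. Hasson and J. Ye, \emph{Zilber's trichotomy in Hausdorff geometric structures}, arXiv:2405.02209.
\bibitem{CO} B. Castle and R. O'Gorman, \emph{Topological reconstruction theorems over uncountable algebraically closed fields}, arXiv:2607.14472.
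\bibitem{ChH} Z. Chatzidakis and E. Hrushovski, \emph{Model theory of difference fields}, Trans. Amer. Math. Soc. 351 (1999).
\bibitem{ChH2} Z. Chatzidakis and E. Hrushovski, \emph{Perfect pseudo-algebraically closed fields are algebraically bounded}, J. Algebra 271 (2004).
\bibitem{CP} Z. Chatzidakis and A. Pillay, \emph{Generic structures and simple theories}, Ann. Pure Appl. Logic 95 (1998).
\bibitem{EHP} P. Eleftheriou, A. Hasson and Y. Peterzil, \emph{Strongly minimal groups in o-minimal structures}, J. Eur. Math. Soc. 23 (2021).
\bibitem{EH} D. Evans and E. Hrushovski, \emph{The automorphism group of the combinatorial geometry of an algebraically closed field}, J. London Math. Soc. 52 (1995).
\bibitem{Gi} J. Gismatullin, \emph{Combinatorial geometries of field extensions}, Bull. London Math. Soc. 40 (2008).
\bibitem{HS} A. Hasson and D. Sustretov, \emph{Incidence systems on Cartesian powers of algebraic curves}, arXiv:1702.05554.
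\bibitem{Hr} E. Hrushovski, \emph{Pseudo-finite fields and related structures}, in Model Theory and Applications, Quad. Mat. 11, 2002.
\bibitem{IM} A. W. Ingleton and R. A. Main, \emph{Non-algebraic matroids exist}, Bull. London Math. Soc. 7 (1975).
\bibitem{KP} B. Kim and A. Pillay, \emph{Simple theories}, Ann. Pure Appl. Logic 88 (1997).
\bibitem{KLOS} J. Koll\'ar, M. Lieblich, M. Olsson and W. Sawin, \emph{Topological reconstruction theorems for varieties}, arXiv:2003.04847.
\bibitem{MP} D. Marker and A. Pillay, \emph{Reducts of $(\mathbb C,+,\cdot)$ which contain $+$}, J. Symbolic Logic 55 (1990).
\bibitem{Ra} E. Rabinovich, \emph{Definability of a field in sufficiently rich incidence systems}, QMW Maths Notes 14, 1993.
\bibitem{Se} J.-P. Serre, \emph{Algebraic Groups and Class Fields}, Grad. Texts in Math. 117, Springer, 1988.
\bibitem{Tao} T. Tao, \emph{Expanding polynomials over finite fields of large characteristic, and a regularity lemma for definable sets}, Contrib. Discrete Math. 10 (2015).
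\bibitem{Zie} M. Ziegler, \emph{A note on generic types}, arXiv preprint, 2006.
\bibitem{Zil} B. Zilber, \emph{A curve and its abstract Jacobian}, Int. Math. Res. Not. (2014).
\end{thebibliography}

\end{document}
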